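\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theoremABC}{Theorem}
\renewcommand{\thetheoremABC}{\Alph{theoremABC}}
\newtheorem{corollaryABC}[theoremABC]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\SH}{\mathrm{SH}}
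\newcommand{\CH}{\mathrm{CH}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}
\sloppy

\title{Equivariant symplectic homology of toric domains\\
Computation via a delayed Floer equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In~\cite{Irie} Irie conjectured that the filtered $\SS^1$-equivariant
symplectic homology of a star-shaped toric domain in $\C^2$ is computed by an
explicit chain complex built from the moment image.

We prove this conjecture and its analogue in every dimension. The proof
deforms Floer's equation to a non-local one whose solutions have only finitely
many Fourier modes. We deduce a minimax formula for all Gutt--Hutchings
capacities $c_k$ of all star-shaped toric domains. It shows that $c_k/k$
converges, and that the conjectured formula for the capacities of $p$-products
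fails for every $p\ne2$.
\end{abstract}

\tableofcontents

\section{Introduction}

A toric domain is a subset of $\C^n$ of the form
\[
   X_\Omega=\mu^{-1}(\Omega),\qquad \mu(z)=(\pi|z_1|^2,\dots,\pi|z_n|^2),
\]
where $\Omega\subset\R^n_{\ge0}$ is compact. It is \textbf{star-shaped} if
$\Omega=[0,1]\cdot\Sigma$, where $\Sigma$ is the radial graph of a positive
continuous function over the standard simplex. The closed characteristics of a
smooth toric domain can be read off from $\Omega$, but the Floer cylinders
between them are much harder to describe. This is the obstacle to computing its
$\SS^1$-equivariant symplectic homology and the capacities $c_k$ which Gutt and
Hutchings~\cite{GH} extract from it.

For convex and for concave toric domains the capacities were found
in~\cite{GH}, and Siegel~\cite{Siegel} gave a chain model in the convex case.
For general star-shaped toric domains in $\C^2$, Irie wrote down a chain
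complex and conjectured that it computes the filtered equivariant symplectic
homology~\cite[\S2.2]{Irie}. Liang~\cite{Liang} treats the cylindrical contact
homology of monotone toric domains in $\C^2$.

The closest earlier work is that of Li and Zhang~\cite{LZ}. They extend Irie's
complex to all dimensions and show that it computes a sheaf theoretic
invariant, the equivariant Chiu--Tamarkin complex. Through~\cite{KSZ} this
determines the non-equivariant symplectic cohomology. The equivariant
comparison with Floer theory is left as a conjecture~\cite[Conj.~1.23]{LZ}, so
their results apply to Irie's conjecture and to the capacities $c_k$ only
conditionally.

\smallskip
Here we compute the equivariant Floer homology itself. Coefficients are
rational unless stated otherwise. For $v\in\Z^n$ and $c\in(0,\infty]$ put
$|v|:=v_1+\dots+v_n$ and
\[
   U_v^c:=\{w\in\R^n_{>0}\setminus\Omega\mid\inner vw<c\},\qquad
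   \Lambda:=\Lambda^*\Q^n,\qquad \Lambda_v:=\Lambda/(v\wedge\Lambda).
\]
For $0<a<b\le\infty$ define, using singular chains, the complex
\begin{equation}\label{eq:model}
\begin{split}
   C^{[a,b)}(\Omega)&:=\bigoplus_{v\in\Z^n}C_*(U_v^b,U_v^a)\otimes\Lambda_v,\\
   d(\sigma\otimes\omega)_v&:=(\p\sigma\otimes\omega)_v
   +(-1)^{\dim\sigma}\sum_{j=1}^n(\sigma\otimes e_j\wedge\omega)_{v-e_j}.
\end{split}
\end{equation}
The degree of $(\sigma\otimes\omega)_v$ is $\dim\sigma+\deg\omega+2|v|+1-n$.
The summands with $v\le0$ vanish. For $n=2$, identifying the degree one part of
$\Lambda_v$ with $\Q$ by $\omega\mapsto\det(v,\omega)$ turns~(\ref{eq:model})
into Irie's complex. Thus the case $n=2$ of the following theorem contains his
conjecture.

\begin{theoremABC}\label{thm:main}
For all compact $\Omega\subset\R^n_{\ge0}$ and $0<a<b\le\infty$ there are
isomorphisms
\[
   \SH_*^{\SS^1,[a,b)}(X_\Omega)\simeq\Ho_*\bigl(C^{[a,b)}(\Omega)\bigr)
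\]
which commute with the maps induced on both sides by $a\le a'$, $b\le b'$, and
$\Omega'\subset\Omega$.
\end{theoremABC}

\begin{proof}
Section~\ref{sec:proof}.
\end{proof}

The part of the complex which determines $c_k$ has a geometric description.
Consider the \textbf{staircase}
\[
   S_k:=\{y\in[0,k]^n\mid\lfloor y_1\rfloor+\dots+\lfloor y_n\rfloor\ge k\}
\]
and, for star-shaped $\Omega$, the sets
\[
   E_k^c:=\{(w,y)\in\Sigma\times S_k\mid\inner yw<c\},\qquad
   Z_k:=\{(w,y)\in\Sigma\times S_k\mid\inner yw=0\}.
\]
The set $Z_k$ is homotopy equivalent to $\SS^{n-2}$; see
Lemma~\ref{le:sphere}. The $k$-th capacity is the level at which this sphere
starts to bound.

\begin{theoremABC}\label{thm:cap}
For every star-shaped toric domain in $\C^n$, $n\ge2$, and every $k\ge1$,
\[
   c_k(X_\Omega)=\inf\bigl\{c>0\bigm|
   \text{$\widetilde\Ho_{n-2}(Z_k)\to\widetilde\Ho_{n-2}(E_k^c)$ is zero}\bigr\}.
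\]
\end{theoremABC}

For $n=2$ the set $Z_k$ consists of two points, and $c_k$ is the mountain pass
value of $\inner yw$ between them.

\begin{corollaryABC}\label{cor:weyl}
Let $X_\Omega$ be star-shaped and
$\mathfrak m(\Omega):=\max_{w\in\Omega}\min_jw_j$. Then
\[
   k\,\mathfrak m(\Omega)\le c_k(X_\Omega)\le(k+n-1)\,\mathfrak m(\Omega).
\]
In particular, $c_k(X_\Omega)/k$ converges to $\mathfrak m(\Omega)$.
\end{corollaryABC}

The upper bound comes from~\cite{GH}. Irie derived the limit for $n=2$ from his
conjecture, and Li and Zhang proved both bounds for their sheaf theoretic
capacities.

\smallskip
Our last result concerns the $p$-product
$X\times_pY:=\bigcup_{0\le s\le1}s^{1/p}X\times(1-s)^{1/p}Y$, which for
$p=\infty$ is the Cartesian product. For $p\ne2$ put $q:=p/(p-2)$, with $q=1$
if $p=\infty$, and $[A,B]:=(A^q+B^q)^{1/q}$. Haim-Kislev and
Ostrover~\cite[Conj.~1.6]{HKO} proposed for the Ekeland--Hofer capacities, and
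likewise for the $c_k$, the formula
\begin{equation}\label{eq:product}
   c_k(X\times_pY)=
   \begin{cases}
      \min_{i+j=k,\ i,j\ge0}\ [c_i(X),c_j(Y)]&\text{, $2<p\le\infty$}\\
      \max_{i+j=k+1,\ i,j\ge1}\ [c_i(X),c_j(Y)]&\text{, $1\le p<2$}
   \end{cases}
\end{equation}
where $c_0:=0$. The case $p=\infty$ goes back to Floer and Chekanov;
see~\cite{LZ} for the history and~\cite{Chen} for products of convex domains.
Li and Zhang disproved the sheaf theoretic version for large $p$ in total
dimension at least eight, and expected it to fail for all $p\ne2$. Write $D(r)$
for the disc of area $r$ and $B^4(1)$ for the ball of capacity one.

\begin{theoremABC}\label{thm:product}
For the Gutt--Hutchings capacities, formula~(\ref{eq:product}) fails for every
$p\ne2$.
\begin{itemize}
\item[a)] For $2<p\le\infty$ it fails for $k=3$, a suitable star-shaped toric
  domain $X\subset\C^2$, and a suitable disc $Y$.
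\item[b)] For $1\le p<2$ it fails for $k=2$, $X=B^4(1)\times D(\frac34)$, and
  $Y=D(1)$.
\end{itemize}
\end{theoremABC}

\begin{proof}[Proof of Theorems~\ref{thm:cap} and~\ref{thm:product} and of
Corollary~\ref{cor:weyl}]
Section~\ref{sec:cap}.
\end{proof}

For $p=\infty$ the total dimension six in a) is the lowest possible, because
polydiscs satisfy~(\ref{eq:product}).

\bigskip\noindent
{\bf Idea of proof.}
The method comes from the work of Frauenfelder and Weber~\cite{FW} on the
regularized free fall. In their non-local heat equation the non-linearity is
multiplication by a number which depends on the whole loop. Hence each Fourier
coefficient solves a scalar linear ode. Connecting flow lines are therefore
confined to an interval of Fourier modes, transversality can be checked in
finite dimensions, and flow lines can be counted by the topology of a sphere.

Floer's equation for a toric Hamiltonian $f\circ\mu$ is not of this kind, but
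it becomes so under the replacement
\[
   \int_0^1f\bigl(\mu(x(t))\bigr)\,dt\quad\rightsquigarrow\quad
   f\Bigl(\int_0^1\mu(x(t))\,dt\Bigr).
\]
This exchange is taken from Frauenfelder's delayed Rabinowitz action
functional~\cite{Fra}. It moves no critical value, and so it preserves filtered
Floer homology. Afterwards all flow lines lie in a finite dimensional space $V$
of trigonometric polynomials.

In polar coordinates an open dense part of $V$ is $\R^n_{>0}$ times a product
of $n$ spheres. The normalized linear flow drives each sphere coordinate to its
lowest Fourier mode $v_j$, and the action to $\inner vw-f(w)$. The standard
cells of the spheres then produce the differential~(\ref{eq:model}).

Loop rotation acts on mode $v_j$ with weight $v_j$. As this weight vanishes at
$v_j=0$, the complex splits along the coordinate hyperplanes. The positive
orthant is the summand which yields the staircases.

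\section{The delayed functional \texorpdfstring{$\Aa$}{A}}

Let $\SS^1=\R/\Z$ and $L^2=L^2(\SS^1,\C^n)$. We write the components of a loop
as $x_j=\sum_mx_{j,m}e^{2\pi imt}$ and put
$\bar\mu(x):=\int_0^1\mu(x(t))\,dt$. The self-adjoint operator $A:=-i\p_t$ acts
on mode $m$ by $2\pi m$.

\begin{definition}\label{def:delayed}
A \textbf{delayed Hamiltonian} of slope $\theta\in\R\setminus\Z$ is a function
\[
   \Hh\colon L^2\to\R,\qquad
   \Hh(x)=\theta\pi\norm x^2+\mathrm{const}+\int_0^1h(t,x(t))\,dt+\Gg(x).
\]
Here $h$ is smooth with compact support. The function $\Gg$ is smooth, vanishes
outside a ball, and has a gradient of the form
\[
   \nabla\Gg(x)=2\pi\bigl(\vartheta_j(x)x_j\bigr)_{j=1}^n+R(x),
\]
where $\vartheta\colon L^2\to\R^n$ and, for each $k$,
$R\colon L^2\to C^k(\SS^1,\C^n)$ are smooth and bounded together with each of
their derivatives. We call $\Hh$ \textbf{local} if $\Gg=0$, and
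\textbf{invariant} if it is invariant under rotation of loops. Its action
functional is
\[
   \Aa_\Hh(x):=\tfrac12\inner{Ax}x-\Hh(x)=\pi\sum_{j,m}m|x_{j,m}|^2-\Hh(x).
\]
\end{definition}

An example is $\Gg(x)=g(\bar\mu(x),Px)$, where $P$ is the orthogonal projection
to finitely many Fourier modes and $g$ is smooth with compact support.

A smooth function $f$ on $\R^n_{\ge0}$ is \textbf{admissible} if
$f(w)=\theta|w|+\mathrm{const}$ outside a compact set, with $\theta\notin\Z$.
It defines invariant delayed Hamiltonians
\[
   \Hh_f^r(x):=(1-r)\int_0^1f(\mu(x(t)))\,dt+rf(\bar\mu(x)),\qquad r\in[0,1].
\]
Note that $\Hh_f^0$ is local and that $\Hh^1_f-\Hh^0_f$ is bounded.

\begin{lemma}[Critical values]\label{le:crit}
The critical values of the action functional of $\Hh_f^r$ form a compact null
set which does not depend on $r$.
\end{lemma}

\begin{proof}
A critical point solves
\[
   \dot x_j=2\pi i\bigl((1-r)\p_jf(\mu(x))+r\,\p_jf(\bar\mu(x))\bigr)x_j.
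\]
Hence $\mu(x(t))$ is a constant $w$, and $w=\bar\mu(x)$. The equation becomes
$\dot x_j=2\pi i\,\p_jf(w)x_j$ and the action becomes
$\inner{\nabla f(w)}w-f(w)$. Neither involves $r$. Periodicity means that
$\p_jf(w)\in\Z$ whenever $w_j\ne0$, and these $w$ form a compact set because
$\theta\notin\Z$. The action is a critical value of $\inner v\cdot-f$ on a face
of the orthant, for some $v\in\Z^n$. Now apply Sard's theorem.
\end{proof}

Numbers outside this set are called \textbf{regular for $f$}.

\section{\texorpdfstring{$L^2$}{L2} gradient equation and Floer homology}

We use the family definition of equivariant Floer
homology~\cite[\S2]{BO},~\cite[\S5.3]{GH}. In this section we check that its
analytic ingredients survive the term $\Gg$. Non-local terms of a similar kind
occur in~\cite{SW,AFS}.

\subsection*{Flow lines}

Fix $N$. On $\SS^{2N+1}\subset\C^{N+1}$ let
$\Phi(\zeta)=\sum_{l=0}^Nl|\zeta_l|^2$. A \textbf{datum} is a smooth family
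$\Hh_\zeta$, $\zeta\in\SS^{2N+1}$, of delayed Hamiltonians of one slope, with
uniform bounds and supports, such that for some $\eps>0$:
\begin{itemize}
\item[(i)] $\Hh_\zeta(x)$ is invariant under simultaneous rotation of $\zeta$
  and $x$;
\item[(ii)] near the $l$-th critical circle of $\Phi$ the function
  $\Hh_\zeta+\eps\Phi(\zeta)$ depends on $\zeta$ only through $\arg\zeta_l$,
  and on that circle $\Aa_{\Hh_\zeta}$ is Morse;
\item[(iii)] $d_\zeta\Hh(-\nabla\Phi)\ge\frac\eps2|\nabla\Phi|^2$.
\end{itemize}
A \textbf{flow line} is a solution $(u,\zeta)$ of
\begin{equation}\label{eq:floer}
   \p_su+Au=\nabla\Hh_{\zeta(s)}(u_s),\qquad \zeta'=-\nabla\Phi(\zeta),
\end{equation}
which converges to stationary solutions as $s\to\pm\infty$. Here
$u_s:=u(s,\cdot)$. By (iii) the action decreases along a flow line at least at
the rate $\norm{\p_su_s}^2+\frac\eps2|\zeta'|^2$. We also consider homotopies
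of data which are non-decreasing in $s$.

\begin{lemma}[Compactness]\label{le:compact}
The flow lines of a datum, or of a non-decreasing homotopy, are uniformly
bounded with all derivatives. The bounds are uniform in compact families of
homotopies, and in the length of the neck when two homotopies are concatenated.
\end{lemma}

\begin{proof}
In all cases the slope $\theta_s$ is non-decreasing, and there are $\delta,T>0$
such that $\mathrm{dist}(\theta_s,\Z)\ge\delta$ outside a set of measure $T$.
Equation~(\ref{eq:floer}) has the form
$\p_su+(A-2\pi\theta_s)u=\rho_s$ with $\norm{\rho_s}\le C$, that is
\[
   u_{j,m}'+2\pi(m-\theta_s)u_{j,m}=\rho_{j,m}.
\]
Integrate from $-\infty$ to $s$ if $m>\theta_s$, and from $+\infty$ to $s$
otherwise. Since $u_{j,m}$ is bounded, we get
\[
   |u_{j,m}(s)|\le e^{2\pi\delta T}\int_\R
   e^{-2\pi\delta|s-s'|}\,|\rho_{j,m}(s')|\,ds'.
\]
By Minkowski's inequality $\norm{u_s}\le Ce^{2\pi\delta T}/\pi\delta$.

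The right hand side of the first equation in~(\ref{eq:floer}) is pointwise at
most $C'(1+|u|)$. Interior estimates for $\p_s-i\p_t$ bound $u$ on unit
cylinders in $W^{1,2}$, hence in $L^4$, hence in $W^{1,4}$. A local $W^{k,4}$
bound on $u$ gives such bounds on $\nabla h(t,u)$, $\vartheta(u_s)$, and
$R(u_s)$, and therefore a local $W^{k+1,4}$ bound on $u$.
\end{proof}

\subsection*{Linearization}

The linearization of~(\ref{eq:floer}) in $u$ is $D_u=\p_s+A-B(s)$, where $B(s)$
is the Hessian of $\Hh_{\zeta(s)}$ at $u_s$. It is symmetric, and it is the sum
of a multiplication operator and a smoothing operator. By
Lemma~\ref{le:compact} it is bounded on each $W^{k,2}(\SS^1)$, uniformly in $s$
and together with its $s$-derivatives.

The abstract results for paths of self-adjoint operators therefore apply.
First, $D_u$ is Fredholm and its index is given by the spectral
flow~\cite{RS1}. Second, flow lines converge exponentially, and a solution of
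$D_u\xi=0$ or of the adjoint equation which vanishes for one $s$ vanishes
identically~\cite[\S3]{RS2}.

A stationary solution over the $l$-th critical circle, with Hessian $A-B$, is
given the degree $2l+n+\iota$. Here $\iota$ is the net number of eigenvalues
which become negative on the way from $A-\pi$ to $A-B$. For local Hamiltonians
$n+\iota$ is the Conley--Zehnder index. A datum or homotopy is \textbf{regular}
if the linearization of the system~(\ref{eq:floer}) is onto along all flow
lines.

\begin{lemma}[Transversality]\label{le:trans}
Every invariant delayed Hamiltonian is a limit of regular data. Strictly
increasing homotopies between regular data, and one-parameter families of them,
become regular after an arbitrarily small perturbation.
\end{lemma}

\begin{proof}
We perturb by functions $\chi(\bar\mu(x))\phi(Px)$, where the cutoff $\chi$
equals one on the region given by Lemma~\ref{le:compact}. Rapidly convergent
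sums over a countable dense set of such functions, with $P$ varying, form a
Banach space of terms $\Gg$ as in Definition~\ref{def:delayed}. Their gradients
at any point of that region are dense in $L^2$, so a generic perturbation makes
the action Morse. Extend it equivariantly over the critical circles, cut it off
in $\zeta$, and subtract $\eps\Phi$. If the perturbation is small compared with
$\eps$, the result is a datum.

The function $\Phi$ descends to a Morse--Smale function on $\C P^N$. By the
Sard--Smale argument it thus suffices to find, for each non-constant flow line
and each non-zero $\eta\in\ker D_u^*$, a perturbation $\Gg$ with
\begin{equation}\label{eq:pairing}
   \int_\R d\Gg_{\zeta(s)}(u_s)\eta_s\,ds\ne0.
\end{equation}
Recall that $\eta_s\ne0$ for all $s$.

If $\zeta$ is not constant, its image in $\C P^N$ is embedded. Pick $s_0$ with
$\zeta(s_0)$ outside the neighborhoods in (ii), and a function with non-zero
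derivative at $u_{s_0}$ in the direction $\eta_{s_0}$. Extend it equivariantly
and multiply by a narrow bump function on $\C P^N$ around $[\zeta(s_0)]$. This
gives~(\ref{eq:pairing}). For homotopies use a bump function in $s$ in
addition.

If $\zeta$ is constant, then $\p_su_s\ne0$ for all $s$, and $s\mapsto u_s$ is
injective since the action strictly decreases. The product
$\inner{\eta_s}{\p_su_s}$ is constant and decays, so it is zero. Hence for
large $P$ the curve $Pu_s$ is embedded on an interval $I$ around $0$, and
$P\eta_s$ is nowhere tangent to it there. The loops $u_s$ with $s\notin I$,
together with the critical points, have compact closure not containing $u_0$.
After enlarging $P$, the projection of this closure misses $Pu_0$. Choose
$\phi$ supported near $Pu_0$ such that $d\phi(Pu_s)P\eta_s$ is non-negative,
and positive at $s=0$. This gives~(\ref{eq:pairing}).
\end{proof}

\subsection*{Floer homology}

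\begin{proposition}[Filtered Floer homology]\label{prop:floer}
For invariant $\Hh$ and regular values $a<b$ of $\Aa_\Hh$ there are finite
dimensional graded vector spaces $\HF^{[a,b)}(\Hh;N)$, computed by any
sufficiently close regular datum. They form a functor of $(\Hh,a,b)$ for the
componentwise order. The map induced by $\Hh\le\Hh+\eps$ is an isomorphism if
$[a,a+\eps]\cup[b,b+\eps]$ contains no critical value of $\Aa_\Hh$. On local
Hamiltonians this functor is the usual one.
\end{proposition}

\begin{proof}
The generators are the $\SS^1$-orbits of stationary solutions with action in
$[a,b)$, and the differential counts rigid flow lines modulo $\R\times\SS^1$.
Lemma~\ref{le:compact} and the decrease of the action give compactness up to
breaking. Apart from the facts above, the usual construction~\cite{Sal,BO}
requires only gluing and orientations.

By elliptic regularity we may view $D_u$ as a Fredholm operator
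$W^{2,2}\to W^{1,2}$ on the cylinder. The non-linearity is local in $s$. It
therefore defines a smooth map between these spaces whose second derivative is
bounded near any cylinder with bounded derivatives, independently of the length
of a neck. This is the quadratic estimate needed in the Newton iteration for
gluing. The paths $B(s)$ with given ends form a convex set, so coherent
orientations are obtained as in~\cite{FH-or}.

Non-decreasing homotopies give chain maps which do not increase the action.
They are unique and compatible with composition up to filtered chain homotopy.
Adding a constant to a datum merely shifts the action window. This proves the
claim about $\Hh+\eps$. It also proves independence of the close datum, because
two close data lie below each other up to small constants. Finally, for local
$\Hh$ one can choose local regular data and homotopies~\cite{FHS}, and then
nothing has been changed.
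\end{proof}

For compact $X\subset\C^n$ the group $\SH^{\SS^1,[a,b)}(X)$ is the direct limit
of the Floer homologies in the window $[a,b)$, taken over $N$ and over the
local regular data whose Hamiltonians are negative on $X$. This is the
equivariant version of the definition in~\cite{FH}. For smooth star-shaped
domains it agrees with the definition through the completion of $X$, and the
maps induced by inclusions are the transfer maps; see~\cite{Vit},
\cite[\S5.1, \S8.2]{CO}, and~\cite[\S7]{GH}.

\begin{proposition}[The delay does not change the homology]\label{prop:delay}
On any finite set of triples $(f,a,b)$, with $a<b$ regular for $f$, there is a
natural isomorphism
\[
   \HF^{[a,b)}(\Hh_f^0;N)\simeq\HF^{[a,b)}(\Hh_f^1;N).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{le:crit} there is $\eps>0$ such that, for all our triples and all
$r$, no critical value is within $2\eps$ of $a$ or $b$. If $|r-r'|$ is below a
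uniform threshold, then
\[
   \Hh_f^r-2\eps\le\Hh_f^{r'}-\eps\le\Hh_f^r\le\Hh_f^{r'}+\eps.
\]
Among the three induced maps, both compositions of two consecutive ones are
isomorphisms. Hence all three are. So $\Hh_f^{r'}-\eps$ is joined to both
$\Hh_f^r$ and $\Hh_f^{r'}$ by continuation isomorphisms, and these are natural
by functoriality. Finitely many such steps lead from $r=0$ to $r=1$.
\end{proof}

\section{Fourier mode intervals}

Fix integers $0<K\le M$. Let $V=V_1\oplus\dots\oplus V_n$ be the space of loops
whose Fourier modes lie in $[-K,M]$, and let $P$ be the projection to $V$. A
datum or homotopy is \textbf{diagonal} if $h=0$ and $\Gg=g(\bar\mu(x),Px)$,
where the functions $\theta_j:=\theta+\p_{w_j}g$ take values in $[-K,M]$. In
this case
\begin{equation}\label{eq:diag}
   \nabla\Hh_\zeta(x)-2\pi(\theta_jx_j)_{j=1}^n\in V.
\end{equation}
The next two propositions are modelled on~\cite[\S4]{FW}.

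\subsection*{Flow lines}

\begin{proposition}[Confinement]\label{prop:interval}
For a diagonal datum or homotopy, every flow line, stationary or not, satisfies
$u_s\in V$ for all $s$.
\end{proposition}

\begin{proof}
For $m\notin[-K,M]$ equations~(\ref{eq:floer}) and~(\ref{eq:diag}) give
\[
   u_{j,m}'+2\pi\bigl(m-\theta_j(s)\bigr)u_{j,m}=0.
\]
The coefficient has a fixed sign and modulus at least $2\pi$. So every non-zero
solution is unbounded at one end.
\end{proof}

\subsection*{Linearization}

\begin{proposition}[Splitting]\label{prop:split}
Along such a flow line the linearization of~(\ref{eq:floer}) is the direct sum
of the linearization of the restricted equation on $V\times\SS^{2N+1}$ and an
invertible complex linear operator on paths in $V^\perp$.
\end{proposition}

\begin{proof}
By~(\ref{eq:diag}) the gradient maps $V$ to $V$ for each $\zeta$. So variations
of $\zeta$, and of $u$ within $V$, contribute only to $V$. For
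$\xi\in V^\perp$ we have $P\xi=0$ and $d\bar\mu(u_s)\xi=0$. Therefore $D_u$
acts on $V^\perp$ as the sum of the scalar operators
$\p_s+2\pi(m-\theta_j(s))$. Each is invertible, with inverse of $L^2$ norm
$O(1/|m|)$. Hence the sum is invertible.
\end{proof}

For admissible $f$ consider the sublevel sets
\[
   V_f^c:=\Bigl\{x\in V\Bigm|\pi\sum_{j,m}m|x_{j,m}|^2-f(\bar\mu(x))<c\Bigr\}.
\]

\begin{corollary}\label{cor:finite}
Let $2N>d+n+2nK+1$. For admissible $f$ with $|\p_jf|<K$ for all $j$, and for
$a<b$ regular for $f$, there are isomorphisms, natural in $(f,a,b)$,
\[
   \HF_d^{[a,b)}(\Hh_f^1;N)\simeq\Ho^{\SS^1}_{d+n+2nK}(V_f^b,V_f^a).
\]
\end{corollary}

\begin{proof}
The proof of Lemma~\ref{le:trans}, carried out in $V$, gives diagonal data
close to $\Hh_f^1$, and diagonal homotopies, whose restrictions to $V$ are
regular. By Propositions~\ref{prop:interval} and~\ref{prop:split} they are
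regular on the full loop space. The two problems have the same moduli spaces,
and the same determinant lines compatibly with gluing.

So the Floer complex is the Morse complex of the action on the manifold
$V\times_{\SS^1}\SS^{2N+1}$, for the pseudo-gradient field~(\ref{eq:floer}). No
eigenvalue on $V^\perp$ crosses zero, and $A-\pi$ has Morse index $2n(K+1)$ on
$V$. Hence the Morse index exceeds the Floer degree by $n+2nK$.

In the $V$-direction the field is a bounded perturbation of a hyperbolic linear
one. So it is complete and the Palais--Smale condition holds. Filtered Morse
homology is therefore the homology of the pair of sublevel sets~\cite{AM}. As
$a$ and $b$ are regular, we may use the sublevel sets of the unperturbed
function. A continuation map is induced by the flow of the $s$-dependent field.
For a non-decreasing homotopy this flow is itself a homotopy to the inclusion
of the sublevel pairs, which proves naturality. Finally, in the given degree
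$\SS^{2N+1}$ may be replaced by $\SS^\infty$.
\end{proof}

\section{Construction of a chain model on \texorpdfstring{$V$}{V}}

Let $\hbar$ be a variable of degree $-2$, acting on $\Lambda[\hbar^{-1}]$ with
$\hbar\cdot\Lambda=0$. On $\bigoplus_{v\in\Z^n}\Lambda[\hbar^{-1}]$ define
\begin{equation}\label{eq:Delta}
   \Delta(\omega)_v:=\sum_{j=1}^n(e_j\wedge\omega)_{v-e_j}
   -(\hbar\,v\wedge\omega)_v.
\end{equation}
Then $\Delta^2=0$. For pairs of spaces $(W_v^b,W_v^a)$ which shrink as $v$
increases, put
\[
   \Kk(W^b,W^a):=\bigoplus_{v\in\Z^n}C_*(W_v^b,W_v^a)\otimes
   \Lambda[\hbar^{-1}],\qquad d=\p+(-1)^{\dim\sigma}\Delta.
\]
Here $(\sigma\otimes\omega\hbar^{-i})_v$ has degree
$\dim\sigma+\deg\omega+2i+2|v|-n$. This is the homological counterpart of the
complex of Li and Zhang~\cite{LZ}.

\begin{remark}[Termwise comparison]\label{rem:termwise}
The operator $\Delta$ raises the exterior degree, which lies between $0$ and
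$n$. This gives a finite filtration whose associated differential is $\p$. So a
map which is a $\p$-quasi-isomorphism for each $v$ is a quasi-isomorphism. In
particular, a subquotient made of $\p$-acyclic summands is acyclic.
\end{remark}

Let $\SS_j^{\le m}\subset V_j$ be the unit sphere in the modes $-K,\dots,m$.
For $v$ in the box $\Gamma:=\{-K,\dots,M\}^n$ let
$B^v:=\prod_j\SS_j^{\le v_j}$.

\begin{lemma}[Equivariant chains of the spheres]\label{le:cells}
The real singular chain complex of $B^v\times_{\SS^1}\SS^\infty$ is connected
by quasi-isomorphisms, natural in $v\in\Gamma$, to
\[
   D^v:=\bigoplus_{v'\in\Gamma,\ v'\le v}\Lambda[\hbar^{-1}]\otimes\R.
\]
The differential is~(\ref{eq:Delta}) with the terms outside $\Gamma$ omitted,
and $(\omega\hbar^{-i})_{v'}$ has degree $\deg\omega+2i+2|v'|+2nK$.
\end{lemma}

\begin{proof}
The set $\SS_j^{\le m}\setminus\SS_j^{\le m-1}$ consists of two cells. One is
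the hemisphere $\mathsf a_m$ of dimension $2(m+K)$ on which the $m$-th
coefficient is real and positive. The other is its complement $\mathsf b_m$, of
one dimension more. With the standard orientations
$\p\mathsf a_m=\mathsf b_{m-1}$ and $\p\mathsf b_m=0$. One full rotation of
loops sweeps $\mathsf a_m$ over $\mathsf b_m$ with degree $m$, and preserves
$\SS_j^{\le m}$.

Label a product of cells of modes $v_1,\dots,v_n$ by $(e_I)_v$, where $I$ is
the set of factors of type $\mathsf b$ and $e_I=\bigwedge_{j\in I}e_j$. These
are exactly the odd dimensional factors, so the product signs are those of
$\Lambda$. The cellular boundary is the first term of~(\ref{eq:Delta}).
Sweeping by the rotation of the $j$-th factor is the operator
$v_je_j\wedge$.

By the equivariant de Rham theorem~\cite{GS}, the real cochains of the Borel
construction are naturally quasi-isomorphic to the Cartan complex. The latter
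consists of polynomials in a degree two variable $\mathsf u$ with invariant
forms as coefficients, and has differential $d-\mathsf u\iota_X$. Here
$X=\sum_jX_j$, where $X_j$ generates the rotation of the $j$-th factor. The
$X_j$ generate an action of a connected torus, so we may restrict to forms
invariant under all of them. For such a form $\beta$, the integral of
$\iota_{X_j}\beta$ over a cell is the integral of $\beta$ over the $j$-th sweep
of that cell.

Together with Stokes' theorem this shows that integration over cells is a chain
map to the dual of $D^v$. It is natural in $v$. It is a quasi-isomorphism, as
one sees by filtering by powers of $\mathsf u$. All homology groups involved
are finite dimensional, so we may dualize.
\end{proof}

For admissible $f$ put
$W_v^c(f):=\{w\in\R^n_{>0}\mid\inner vw-f(w)<c\}$.

\begin{proposition}[Homology of the sublevel sets]\label{prop:model}
Given $d$ and $K$, let $M$ be sufficiently large. For admissible $f$ with
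$|\p_jf|<K$ and real $a<b$ there are isomorphisms, natural in $(f,a,b)$,
\[
   \Ho^{\SS^1}_{d+n+2nK}(V_f^b,V_f^a;\R)
   \simeq\Ho_d\bigl(\Kk(W^b(f),W^a(f))\bigr)\otimes\R.
\]
\end{proposition}

\begin{proof}
{\bf Step 1.} Polar coordinates.
\\
The subspaces $\{x_j=0\}$ have codimension $2(M+K+1)$. For large $M$, removing
them from open invariant subsets of $V$ does not change equivariant homology in
degrees up to $d+n+2nK$. On their complement write $x_j=\sqrt{w_j/\pi}\,y_j$
with $w\in\R^n_{>0}$ and $y\in B:=B^{(M,\dots,M)}$. The action becomes
\[
   \inner{\nu(y)}w-f(w),\qquad\nu_j(y):=\sum_mm|y_{j,m}|^2.
\]

\smallskip\noindent
{\bf Step 2.} Flowing to the lowest mode.
\\
Consider the equivariant flow $y_j\mapsto e^{-sA}y_j/\norm{e^{-sA}y_j}$ on $B$.
Along it
\[
   \tfrac d{ds}\nu_j=-4\pi\sum_m(m-\nu_j)^2|y_{j,m}|^2\le0,
\]
and $\nu_j$ converges to the lowest mode $\ell_j(y)$ present in $y_j$. The set
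$\{\ell\le v\}$ deformation retracts equivariantly to $B^v$, by scaling down
the modes above $v_j$. Apply Lemma~\ref{le:lattice} to
$B\times_{\SS^1}\SS^\infty$, with the complexes of Lemma~\ref{le:cells}. It
identifies the left hand side with the real homology in degree $d$ of the
subquotient of $\Kk$ formed by the summands with $v\in\Gamma$.

\smallskip\noindent
{\bf Step 3.} The remaining lattice points.
\\
If $v_j<-K$, then $\p_j(\inner v\cdot-f)\le-1$. Translation in the direction
$e_j$ deforms $W_v^b(f)$ into $W_v^a(f)$ and preserves both sets. By
Remark~\ref{rem:termwise} the subcomplex formed by all $v$ with some $v_j<-K$
is acyclic. In the quotient, the summands with $v\in\Gamma$ form a subcomplex.
All other summands lie in degrees at least $2(M+1-(n-1)K)-n$, which exceeds
$d+1$ for large $M$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
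Fix the degree $d$. By separability there is a countable set $\mathcal F$ of
admissible functions with the following property: for each compact $\Omega$,
the Hamiltonians $f\circ\mu$ with $f\in\mathcal F$ and $f|_\Omega<0$ are
cofinal among the local Hamiltonians negative on $X_\Omega$. By
Lemma~\ref{le:crit} there is a countable dense set of numbers which are regular
for all $f\in\mathcal F$. Let $\mathcal P$ be the countable ordered set of
triples $(f,a',b')$ with $f\in\mathcal F$ and $a'<b'$ in this dense set.

\smallskip\noindent
{\bf Step 1.} On $\mathcal P$ there is a natural isomorphism
\begin{equation}\label{eq:step1}
   \varinjlim_N\HF_d^{[a',b')}(\Hh_f^0;N)
   \simeq\Ho_d\bigl(\Kk(W^{b'}(f),W^{a'}(f))\bigr).
\end{equation}
The Hessian of $f\circ\mu$ is bounded, so generators over the $l$-th critical
circle have degree at least $2l-C(f)$. Hence the limit on the left is attained
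at a finite $N$. Given a finite subset of $\mathcal P$, choose first $K$, then
$M$, and then $N$ large enough for all its members.
Proposition~\ref{prop:delay}, Corollary~\ref{cor:finite}, and
Proposition~\ref{prop:model} give a natural isomorphism on that subset after
tensoring with $\R$. In particular, both sides are finite dimensional.
Lemma~\ref{le:patch} now yields~(\ref{eq:step1}).

\smallskip\noindent
{\bf Step 2.} Passing to the limit.
\\
Take the direct limit of~(\ref{eq:step1}) over the triples with $f|_\Omega<0$,
$a'<a$, and $b'<b$. The left hand side becomes
$\SH_d^{\SS^1,[a,b)}(X_\Omega)$. Put
\[
   U:=\R^n_{>0}\setminus\Omega,\qquad
   L_v^c:=\{w\in\R^n_{>0}\mid\inner vw<c\}.
\]
The supremum of our functions $f$ is $0$ on $\Omega$ and $\infty$ elsewhere. So
the open sets $W_v^{c'}(f)$ with $c'<c$ increase to $U\cup L_v^c$, and
\[
   \SH_d^{\SS^1,[a,b)}(X_\Omega)\simeq
   \Ho_d\bigl(\Kk(U\cup L^b,U\cup L^a)\bigr).
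\]
All these isomorphisms come from the single natural
isomorphism~(\ref{eq:step1}). They are therefore natural in $(\Omega,a,b)$.

\smallskip\noindent
{\bf Step 3.} Mayer--Vietoris.
\\
We have $U\cap L_v^c=U_v^c$. By excision and Remark~\ref{rem:termwise} the map
\[
   \Kk(L^b,L^a)/\Kk(U^b,U^a)\to\Kk(U\cup L^b,U\cup L^a)
\]
is a quasi-isomorphism. For $c>0$ the set $L_v^c$ is convex and non-empty, so
$\Kk(L^b,L^a)$ is acyclic. Consequently
\begin{equation}\label{eq:big}
   \SH_d^{\SS^1,[a,b)}(X_\Omega)\simeq\Ho_{d-1}\bigl(\Kk(U^b,U^a)\bigr).
\end{equation}

\smallskip\noindent
{\bf Step 4.} Eliminating $\hbar$.
\\
Taking the $\hbar^0$ coefficient modulo $v\wedge\Lambda$ is a natural
surjective chain map $\Kk(U^b,U^a)\to C^{[a,b)}(\Omega)$ which raises degrees
by one. We show that its kernel is acyclic.

The summand $v=0$ vanishes since $a>0$. For $v\ne0$ the complex
$(\Lambda,v\wedge)$ is exact. Hence $-\hbar\,v\wedge$ is exact on the kernel of
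$\Lambda[\hbar^{-1}]\to\Lambda_v$. Choose a contraction $\mathsf h_v$ of it and
let $\mathsf h:=(-1)^{\dim\sigma}\,1\otimes\mathsf h_v$. Then
\[
   d\mathsf h+\mathsf hd=1+\mathsf n,
\]
where $\mathsf n$ keeps the simplex $\sigma$ and replaces $v$ by the vectors
$v-e_j$. The image of $\sigma$ is compact in $\R^n_{>0}$. So after finitely
many such replacements it lies in $U_v^a$, and the term vanishes. Thus
$\mathsf n$ is locally nilpotent. The chain map $1+\mathsf n$ is therefore both
invertible and null-homotopic, so the kernel is acyclic.
\end{proof}

\section{Staircases and capacities}\label{sec:cap}

In this section $X_\Omega$ is star-shaped and $n\ge2$. For $n=1$
Corollary~\ref{cor:weyl} is the known formula for discs.

\begin{lemma}[The zero level]\label{le:sphere}
Let $\Pi\colon\R^n\to\R^{n-1}$ be a linear map whose kernel is spanned by a
vector with positive entries. Then $(w,y)\mapsto\Pi(y-w)$ is a homotopy
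equivalence $Z_k\to\R^{n-1}\setminus\{0\}$.
\end{lemma}

\begin{proof}
On $Z_k$ the non-zero vectors $y$ and $w$ have disjoint supports. So $x=y-w$
lies in $\mathcal R:=\{x\mid\min_jx_j<0<\max_jx_j\}$. A homotopy inverse
$\mathcal R\to Z_k$ rescales the negative part of $x$ to lie on $\Sigma$, and
the positive part to have largest entry $k$. The map $\Pi$ sends the open set
$\mathcal R$ onto $\R^{n-1}\setminus\{0\}$, and its fibers are intervals.
\end{proof}

\subsection*{The minimax formula}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
Both sides are monotone and homogeneous in $\Omega$, so we may assume that
$\Sigma$ is smooth. We use the following facts from~\cite{GH}; see
also~\cite[\S3.2]{Irie}. The group $\CH^b:=\SH^{\SS^1,[a,b)}(X_\Omega)$ is
independent of small $a>0$, one has $\CH^\infty_{n-1+2k}\simeq\Q$, and
\begin{equation}\label{eq:ck}
   c_k(X_\Omega)=\inf\{b\mid
   \text{$\CH^b_{n-1+2k}\to\CH^\infty_{n-1+2k}$ is non-zero}\}.
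\end{equation}

\smallskip\noindent
{\bf Step 1.} A direct summand.
\\
For $J=\{j_1<\dots<j_r\}$ let
$g_J:=\iota_{j_1}\cdots\iota_{j_r}(e_1\wedge\dots\wedge e_n)$, where $\iota_j$
is contraction with the $j$-th dual basis vector. Then
$e_{j_m}\wedge g_J=(-1)^{m-1}g_{J\setminus j_m}$, and $e_j\wedge g_J=0$ for
$j\notin J$. To the basis element $(g_J\hbar^{-i})_v$ we attach the unit cube
$Q$ with upper corner $v$ and lower corner $v^-:=v-\sum_{j\in J}e_j$, and the
weight $|v^-|+i+1$.

Both terms of~(\ref{eq:Delta}) preserve the weight. The first also preserves
$v^-$. The second raises an entry of $v^-$ from $v_j-1$ to $v_j$, with
coefficient $\pm v_j$. This coefficient vanishes when the entry passes from
$-1$ to $0$. Hence the elements of weight $k$ with $v^-\ge0$ define a direct
summand $\Kk_k$ of $\Kk(U^b,U^a)$, compatibly with changes of $a$ and $b$.

The corresponding cubes are those of $[0,k]^n$ which are not contained in
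$S_k$. For them put
\[
   [Q]:=(-1)^r\,v_1^-!\cdots v_n^-!\ (g_J\hbar^{-i})_v,\qquad i=k-1-|v^-|,
\]
and put $[Q]:=0$ for $Q\subset S_k$. The factorials absorb the coefficients
$v_j$, and we get
\[
   \Delta[Q]=\sum_{m=1}^r(-1)^{m-1}\bigl([Q_m^+]-[Q_m^-]\bigr),
\]
where $Q_m^\pm$ are the upper and lower faces in the direction $j_m$. This is
the cubical boundary operator of the pair $([0,k]^n,S_k)$.

\smallskip\noindent
{\bf Step 2.} The homology of the summand.
\\
Let $B$ be $[0,k]^n$ or $S_k$. Apply Lemma~\ref{le:lattice} with $W=U$, $f=0$,
$\nu(y)=y$, and the flow $y_j'=-\sin^2\pi y_j$, so that
$\ell_j(y)=\lfloor y_j\rfloor$. The set $\{\ell\le v\}$ deformation retracts to
the cubical complex $B\cap\{y\le v\}$, and we let $D_v$ be spanned by the cubes
of $B$ with upper corner $v$. The lemma shows that
$\bigoplus_vC_*(U_v^b,U_v^a)\otimes D_v$ computes the homology of the pair of
sublevel sets of $\inner yw$ on $U\times B$.

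For $B=[0,k]^n$ this homology vanishes, because both sets retract to
$U\times\{0\}$. For $B=S_k$ it is $\Ho_*(E_k^b,E_k^a)$. Indeed, radial
projection of $U$ to the interior of $\Sigma$ has intervals as fibers on each
sublevel set. Moreover, deleting $\p\Sigma\times S_k$ from an open subset of
$\Sigma\times S_k$ does not change its homology.

By Step~1 the quotient of these two complexes is $\Kk_k$, where
$\sigma\otimes[Q]$ has degree $\dim\sigma+\dim Q+2k-2$. By~(\ref{eq:big}) we
conclude that
\[
   \Ho_{d-2k}(E_k^b,E_k^a)\quad\text{is a natural direct summand of}\quad
   \SH_d^{\SS^1,[a,b)}(X_\Omega).
\]

\smallskip\noindent
{\bf Step 3.} Letting $a$ tend to zero.
\\
As a natural summand of $\CH^b$, the group $\Ho_*(E_k^b,E_k^a)$ is independent
of small $a$. Identify $\Sigma$ radially with the simplex. Then $Z_k$ is a
subpolyhedron of $\Sigma\times S_k$. So there are inclusions
$Z_k\subset E_k^{a'}\subset\mathcal N\subset E_k^a$ in which $\mathcal N$
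deformation retracts to $Z_k$. On the homology of $E_k^b$ relative to these
sets, both compositions of two consecutive maps are isomorphisms. Hence
$\Ho_*(E_k^b,E_k^a)\simeq\Ho_*(E_k^b,Z_k)$.

The space $E_k^\infty=\Sigma\times S_k$ is contractible. By
Lemma~\ref{le:sphere},
\[
   \Ho_{n-1}(E_k^\infty,Z_k)\simeq\widetilde\Ho_{n-2}(Z_k)\simeq\Q,
\]
so this summand is all of $\CH^\infty_{n-1+2k}$. Therefore the map
in~(\ref{eq:ck}) is non-zero if and only if the boundary map
$\Ho_{n-1}(E_k^b,Z_k)\to\widetilde\Ho_{n-2}(Z_k)$ is onto. By exactness this
means that $\widetilde\Ho_{n-2}(Z_k)\to\widetilde\Ho_{n-2}(E_k^b)$ is zero.
\end{proof}

\begin{lemma}[Lower bounds]\label{le:lower}
Let $\Pi$ be as in Lemma~\ref{le:sphere}, and let
$G\colon\Sigma\times S_k\to\R^{n-1}$ be continuous. Suppose that
$G+\tau\Pi(y-w)$ has no zero on $Z_k$ for any $\tau\ge0$. Then
\[
   c_k(X_\Omega)\ge\inf\{\inner yw\mid G(w,y)=0\}.
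\]
\end{lemma}

\begin{proof}
For $c$ below the infimum, $G$ maps $E_k^c$ to $\R^{n-1}\setminus\{0\}$. Its
restriction to $Z_k$ is homotopic to a homotopy equivalence. So the homology of
$Z_k$ injects into that of $E_k^c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weyl}]
Pick $w^*\in\Sigma$ with $\min_jw^*_j=\mathfrak m(\Omega)$. Let $\Pi$ have
kernel $\R w^*$ and put $G:=-\Pi w$. On $Z_k$ the vector $\tau y-w$ has a
negative and a non-negative entry, so it is not in the kernel. The zeros of $G$
have $w=w^*$, and $\inner y{w^*}\ge k\,\mathfrak m(\Omega)$ on $S_k$.
Lemma~\ref{le:lower} gives the lower bound. The upper bound holds because
$X_\Omega$ lies in the union of cylinders
$\{\min_j\pi|z_j|^2\le\mathfrak m(\Omega)\}$, whose $k$-th capacity is
$(k+n-1)\mathfrak m(\Omega)$ by~\cite{GH}.
\end{proof}

\subsection*{Products}

Let $X$ be a star-shaped toric domain with hypersurface $\Sigma'$. Then
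$X\times_pD(r)$ is star-shaped and toric, with
\[
   \Sigma=\{(\alpha w',\beta r)\mid w'\in\Sigma',\ \alpha,\beta\ge0,\
   \alpha^{p/2}+\beta^{p/2}=1\}.
\]
For $p=\infty$ the last condition reads $\max(\alpha,\beta)=1$. By H\"older's
inequality and its reverse,
\begin{equation}\label{eq:hoelder}
   \alpha A+\beta B\le[A,B]\quad(p>2),\qquad
   \alpha A+\beta B\ge[A,B]\quad(p<2).
\end{equation}
For convex toric domains we use the formula
$c_k=\min_v\max_{w\in\Omega}\inner vw$, where $v\in\Z^n_{\ge0}$ and
$|v|=k$~\cite[Thm.~1.6]{GH}.

\begin{proof}[Proof of Theorem~\ref{thm:product}]
a) For small $\eps>0$ let $\Sigma'$ be the polygonal line through
\[
   (1,0),\quad(\tfrac1\eps,\tfrac35),\quad(1-\eps,\eps),\quad(0,1).
\]
Then $X$ contains $B^4(1)$, so $c_1(X)\ge1$ and $c_3(X)\ge2$.
Corollary~\ref{cor:weyl} gives $c_2(X)\ge\frac65$. Define $r$ by
$[1,r]=\frac95$. Since $q\ge1$ we have $r\ge\frac45$. For $Y=D(r)$ and $k=3$
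the right hand side of~(\ref{eq:product}) is at least
\begin{equation}\label{eq:rhs}
   \min\{2,\ [\tfrac65,r],\ [1,2r],\ 3r\}>\tfrac95,
\end{equation}
and this bound does not depend on $\eps$.

Consider the following path $(w'(t),y(t))$ in $\Sigma'\times S_3$, where
$S_3\subset\R^3$ and arrows denote straight segments.
\[
\begin{array}{l|l|l}
   w'&y&y_1w_1'+y_2w_2'\\ \hline
   (1,0)\to(\frac1\eps,\frac35)\to(1-\eps,\eps)&(0,3,0)&\le\frac95\\
   (1-\eps,\eps)&(0,3,0)\to(1,3,1)\to(1,1,1)&\le1+2\eps\\
   (1-\eps,\eps)\to(0,1)&(1,1,1)&=1\\
   (0,1)&(1,1,1)\to(3,1,1)\to(3,0,0)&\le1
\end{array}
\]
We have $y_3=0$ in the first row and $y_3\le1$ in the others. Letting
$(\alpha,\beta)$ run through its curve, we obtain a square
$\bigl((\alpha w'(t),\beta r),y(t)\bigr)$ in $\Sigma\times S_3$.
By~(\ref{eq:hoelder}), on this square $\inner yw\le[1+2\eps,r]$.

The two sides given by the ends of the path lie in $Z_3$. On the side
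$\alpha=0$ raise $y_1$ to $3$ and then lower $y_3$ to $0$. On the side
$\beta=0$ raise $y_3$ to $3$ and then lower $y_1$ and $y_2$ to $0$. These
deformations stay in $S_3$, fix $w$, do not increase $\inner yw$, and end in
$Z_3$. Attaching them to the square gives a disc with boundary in $Z_3$. This
boundary projects to $\p\Sigma$ with degree $\pm1$, so it generates
$\Ho_1(Z_3)$. By Theorem~\ref{thm:cap},
\[
   c_3(X\times_pD(r))\le[1+2\eps,r].
\]
As $\eps\to0$ this tends to $\frac95$. So for small $\eps$ it is below the
minimum in~(\ref{eq:rhs}).

\smallskip
b) Here $\Sigma'=\{\max(w_1+w_2,\frac43w_3)=1\}$, $c_1(X)=\frac34$, and
$c_2(X)=1$. For $k=2$ the right hand side of~(\ref{eq:product}) is
$\max\{[1,1],[\frac34,2]\}$. Both numbers are smaller than $[\frac32,1]$. For
the second this amounts to $((\frac34)^q-1)(2^q-1)<0$, which holds since $q<0$.
So it suffices to prove that $c_2(X\times_pD(1))\ge[\frac32,1]$.

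Fix $0<\eta<\frac14$. Let $\kappa\colon\R\to[1-\eta,2-\eta]$ be continuous,
equal to $1-\eta$ on $(-\infty,1-\eta]$ and to $2-\eta$ on $[1,\infty)$. Define
\begin{align*}
   G(w,y)&:=\bigl(y_1-y_2,\ w_1+w_2-\tfrac43w_3,\ y_4-\kappa(y_1)\bigr),\\
   \Pi x&:=(x_1-x_2,\ x_3-x_1-x_2,\ x_4-x_3).
\end{align*}
The kernel of $\Pi$ is spanned by $(1,1,2,2)$. At a zero of $G$ we have
$w_1+w_2=\alpha$ and $w_3=\frac34\alpha$, so that
\[
   \inner yw=\alpha(y_1+\tfrac34y_3)+\beta\kappa(y_1).
\]
If $y_1\le1-\eta$, then $y_1,y_2,y_4<1$, and $y\in S_2$ forces $y_3=2$. If
$1-\eta<y_1<1$, it forces $y_3\ge1$. In both cases
$\inner yw\ge\frac32\alpha+(1-\eta)\beta$. If $y_1\ge1$, then
$\inner yw\ge\alpha+(2-\eta)\beta$. By~(\ref{eq:hoelder}), in all three cases
\[
   \inner yw\ge(1-\eta)[\tfrac32,1].
\]
In particular, $G$ has no zero on $Z_2$.

Now let $\tau>0$ and $(w,y)\in Z_2$, and put $x=y-w$. Then $y$ and $w$ are the
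positive and negative parts of $x$. If the first two components of
$G+\tau\Pi x$ vanish, then $x_1,x_2,x_3$ are all positive, all zero, or all
negative. In the first two cases $w_4>0$ and $y_4=0$, so the third component is
negative. In the last case $y_4=2$, so it is positive. Hence
Lemma~\ref{le:lower} applies. Letting $\eta\to0$ completes the proof.
\end{proof}

\appendix

\section{Sublevel sets over a lattice and patching of isomorphisms}

The first lemma is an instance of the standard bar resolution. Let
$\Gamma\subset\Z^n$ be a finite box. Let $B$ be a space with a continuous map
$\nu\colon B\to\R^n$ and a flow along which each $\nu_j$ is non-increasing.
Assume that $\nu$ converges along the forward orbit of each $y$ to a point
$\ell(y)\in\Gamma$, and put $O^v:=\{\ell\le v\}$. For open
$W\subset\R^n_{>0}$, continuous $f$, and $c\le\infty$ put
\[
   E:=\{(w,y)\in W\times B\mid\inner{\nu(y)}w-f(w)<c\},\qquad
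   W_v:=\{w\in W\mid\inner vw-f(w)<c\}.
\]

\begin{lemma}[Sublevel sets]\label{le:lattice}
Work over a field. Let $\bigoplus_{v\in\Gamma}D_v$ be a non-negatively graded
complex in which each $D^v:=\bigoplus_{v'\le v}D_{v'}$ is a subcomplex. Suppose
that $C_*(O^v)$ and $D^v$ are connected by quasi-isomorphisms natural in $v$.
Then $C_*(E)$ and $\bigoplus_vC_*(W_v)\otimes D_v$ are connected by
quasi-isomorphisms which are natural with respect to increasing $f$ and $c$.
\end{lemma}

\begin{proof}
Each $\ell_j$ is an infimum of continuous functions and has integer values. So
the sets $O^v$ are open. Let
\[
   E':=\bigcup_vW_v\times O^v=\{(w,y)\mid\inner{\ell(y)}w-f(w)<c\}.
\]
The forward flow preserves $E\subset E'$ and moves each compact subset of $E'$
into $E$. Hence the inclusion is a weak homotopy equivalence.

Consider the double complex
\[
   \bigoplus_{r\ge0}\ \bigoplus_{v^0<\dots<v^r}C_*(W_{v^r}\times O^{v^0}),
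\]
whose second differential is the alternating sum of the inclusions given by
omitting one $v^i$. It is augmented to the chains of $E'$ subordinate to the
open cover by the sets $W_v\times O^v$. Fix such a simplex. The $v$ for which
it lies in $W_v\times O^v$ form a non-empty set closed under componentwise
minimum. This ordered set has a least element, so its nerve is contractible.
The copies of our simplex in the double complex span the chain complex of that
nerve. Hence the augmentation is a quasi-isomorphism.

By the Eilenberg--Zilber theorem and the hypothesis, we may replace the terms
of the double complex by $C_*(W_{v^r})\otimes D^{v^0}$. The new double complex
is augmented to $\bigoplus_vC_*(W_v)\otimes D_v$. For a simplex $\sigma$ in
$W_{v'}$ and a basis vector of $D_{v'}$, the relevant ordered set is
$\{v\ge v'\mid\sigma\subset W_v\}$. It has the least element $v'$. So this
augmentation is a quasi-isomorphism too. All maps used are natural.
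\end{proof}

\begin{lemma}[Patching]\label{le:patch}
Let $F$ and $F'$ be functors from a countable ordered set to finite dimensional
$\Q$-vector spaces. If $F\otimes\R$ and $F'\otimes\R$ are isomorphic on every
finite subset, then $F$ and $F'$ are isomorphic.
\end{lemma}

\begin{proof}
Exhaust the ordered set by finite subsets
$\mathcal P_1\subset\mathcal P_2\subset\cdots$. The natural transformations
$F\to F'$ on $\mathcal P_i$ are the solutions of a rational linear system. The
product of their determinants is a polynomial on the solution space. It is
non-zero at a real point, hence at a rational one. So the set $I_i$ of
isomorphisms on $\mathcal P_i$ is non-empty.

The set $I_i$ is one orbit of the group of units of the finite dimensional
algebra $\mathcal E_i:=\mathrm{End}(F|_{\mathcal P_i})$. For fixed $i$ the
images of $\mathcal E_j$ in $\mathcal E_i$ stabilize as $j\to\infty$. A
surjection of finite dimensional algebras is surjective on units. Therefore the
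images of the unit groups stabilize, and so do the images of $I_j$ in $I_i$.
The stable images form a sequence of non-empty sets and surjections. Its
inverse limit is non-empty, and any element of it is an isomorphism
$F\to F'$.
\end{proof}

\end{document}
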